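\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The $q$-Whittaker particle system on the infinite lattice]{Stationary measures and logarithmic fluctuations of the driven two-dimensional $q$-Whittaker particle system on the infinite lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Corwin and Toninelli proved that the $q$-Whittaker dynamics on a finite torus preserves a $q$-deformation of the uniform dimer measure. We extend this to the infinite lattice, for every $q\in[0,1)$ and every non-extremal slope, and show that the stationary process has the features predicted for the anisotropic KPZ class. The variance of the height is bounded above and below by multiples of the logarithm, both in time and in space. The speed of growth is computed in terms of a linear integral equation, and its Hessian has strictly negative determinant at every slope. For $q>0$ no determinantal formulas are available; we use instead the Bethe ansatz for $q$-bosons and three sum rules.
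\end{abstract}
\maketitle

\section{Introduction}

According to a prediction of Wolf \cite{Wolf}, the large-scale behavior of a $(2+1)$-dimensional growth model is decided by the Hessian of its speed $v$, seen as a function of the slope. If $\det D^2v\le0$ the model is in the anisotropic KPZ class, and its fluctuations should grow only logarithmically. The particle models for which this has been proved, reviewed in \cite{BT}, have determinantal stationary measures. Here we treat a model outside that family.

The $q$-Whittaker particle system of Borodin and Corwin \cite{BC} consists of interlacing rows of particles. A particle $p$ jumps one step to the right at rate
\begin{equation}\label{rate}
r_p=\frac{(1-q^{B_p})(1-q^{D_p+1})}{1-q^{C_p+1}},\qquad q\in[0,1),
\end{equation}
and pushes the particles stacked directly above it. The integers $A_p,B_p,C_p,D_p$ measure the distances from $p$ to its right, lower right, lower left and left neighbors. Corwin and Toninelli \cite{CT} proved that on a torus the weights
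\begin{equation}\label{weight}
\prod_p\frac{(q;q)_{A_p}}{(q;q)_{B_p}(q;q)_{C_p}},\qquad (q;q)_n=(1-q)\cdots(1-q^n),
\end{equation}
are stationary. They left open the extension to the infinite lattice and the proof of anisotropic KPZ behavior. Borodin and Toninelli \cite{BT} later recorded logarithmic growth for this model as a conjecture, and singled it out as a case where the speed and the sign of $\det D^2v$ were not accessible by computation.

Our main result, Theorem \ref{main}, answers these questions for spatially homogeneous rates. For every $q\in[0,1)$ and every non-extremal slope we construct a Gibbs measure on the infinite lattice from which the dynamics is well defined and stationary. We compute $v$ and prove that $\det D^2v<0$. The displacement of a particle in time $t$ has variance of order exactly $\log t$, and height differences at distance $r$ have variance of order $\log r$. We do not prove that the Gibbs measure of a given slope is unique, nor that the fluctuations are Gaussian.

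The closest earlier results concern the two ends of the range of $q$. For $q=0$ the model is that of Borodin and Ferrari \cite{BF}, who obtained Gaussian fluctuations on the scale $\sqrt{\log t}$ for a packed initial condition. Toninelli \cite{Ton} constructed the stationary process for $q=0$ and proved an upper bound of this order for some slopes; see Chhita, Ferrari and Toninelli \cite{CFT} for the speed and for general slopes. Gaussian limits as $q\to1$ were studied in \cite{BCT,BCF}. We know of no earlier result of this kind at fixed $q\in(0,1)$.

Several ingredients of the proof are borrowed. The transfer matrix of \eqref{weight} is built from the commuting operators that van Diejen \cite{vD} diagonalized and that Korff \cite{Korff} related to $q$-bosons and cylindric $q$-Whittaker functions. That a single row evolves as a Markov chain is an instance of the intertwining construction of \cite{DF,BF,BC}. Bounding density fluctuations by a sum rule and a lower bound on excitation energies is a classical device of the theory of quantum liquids, cf.\ \cite{Fey}, and the dressed energy is due to Yang and Yang \cite{YY}. For the equilibrium six-vertex model, logarithmic variance was proved in \cite{DKMO}, and a spectral representation of height correlations is central to the proof of Gaussian free field convergence in \cite{DKLM}. The elliptic equation for $v$ follows the ideas of \cite{RS,BT}.

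The main new steps are a bound on all low-lying eigenvalues that is uniform in the volume (Proposition \ref{landau}), its use to control fluctuations in time from both sides, a construction of the dynamics that needs no monotonicity, and a maximum principle that makes the sign of the Hessian strict.

\subsubsection*{Outline}
Section \ref{sec.model} describes the state space, the Gibbs measures and the transfer matrix, and Section \ref{sec.dyn} the dynamics. In Section \ref{sec.main} we state the theorem and reduce it to estimates on a cylinder, which are proved in Sections \ref{sec.spec} and \ref{sec.fluct}. Section \ref{sec.hess} deals with the Hessian.

\section{State space and Gibbs measures}\label{sec.model}

\subsection{Description as an interacting particle system}
Particles are labeled by $p=(i,j)\in\Z^2$, where $i$ is the row. If $x_p$ is the position of $p$, we call $y_p=x_p-j$ its height. The interlacing conditions of \cite{CT} define the state space
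\[
\Omega=\{y\in\Z^{\Z^2}:\ y_{i-1,j}\le y_{i,j}\le y_{i-1,j+1}\text{ for all }i,j\},
\]
and the distances in \eqref{rate} and \eqref{weight} are
\[
A_p=y_{i,j+1}-y_p,\quad B_p=y_{i-1,j+1}-y_p,\quad C_p=y_p-y_{i-1,j},\quad D_p=y_p-y_{i,j-1}.
\]
Note that $B_p+C_p=A_{i-1,j}$ and $D_p=A_{i,j-1}$.

\begin{Definition}
A Gibbs measure is a law on $\Omega$ modulo additive constants under which, given the configuration outside a finite set of labels, the heights inside have probability proportional to the factors of \eqref{weight} that involve them. If it is invariant under translations of the labels, its slope is $(\alpha,\gamma)=(\E A_p,\E C_p)$. The slope is non-extremal if $0<\gamma<\alpha<\infty$.
\end{Definition}

We fix $q\in[0,1)$ and a non-extremal slope. The positive constant $c$, and the constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $q,\alpha,\gamma$ unless we say otherwise.

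\subsection{The transfer matrix}
Let $m$ be large and $n=\lfloor\alpha m\rfloor$. A \emph{row} is a non-decreasing sequence $y\in\Z^\Z$ with $y_{j+m}=y_j+n$. Its gaps are $\eta_j=y_{j+1}-y_j$, $j\in\Z/m\Z$. We let $e_j$ be the indicator of $j+m\Z$, and $(\sigma y)_j=y_{j+1}$. We write $y\prec y'$ if $y'=y+\xi$ with $0\le\xi_j\le\eta_j$; then $|\xi|$ is the sum of $\xi_j$ over a period and $b_j=\eta_j-\xi_j$.

Let $\mathcal H$ be the space of functions of the gaps, with scalar product weighted by $\Delta(y)=\prod_j(q;q)_{\eta_j}^{-1}$. For $0\le r\le n$ and $a>0$ set
\[
T_rf(y)=\sum_{|\xi|=r}\prod_j\frac{(q;q)_{\eta_j}}{(q;q)_{b_j}(q;q)_{\xi_j}}\,f(y+\xi),\qquad T(a)=\sum_ra^rT_r .
\]
Then $T_nf=f\circ\sigma$ is unitary. The gaps of $y'$ are $\eta'_j=b_j+\xi_{j+1}$, so the adjoint has kernel
\begin{equation}\label{adj}
T(a)^*(y',y)=a^{|\xi|}\prod_j\frac{(q;q)_{\eta_j'}}{(q;q)_{b_j}(q;q)_{\xi_j}},\qquad\text{and}\quad T_r^*=T_{n-r}T_n^{-1}.
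\end{equation}
We will mostly use
\[
H=(1-q)T_1=\sum_jh_j,\qquad h_jf(y)=(1-q^{\eta_j})f(y+e_j).
\]
In the orthonormal basis of normalized indicators, $h_j$ acts only on $\eta_{j-1},\eta_j$. It is a weighted shift with weights $\sqrt{(1-q^{\eta_j})(1-q^{\eta_{j-1}+1})}$, so $\|h_j\|\le1$.

Put $K(\theta)=(1-q^2)/(1-2q\cos\theta+q^2)$ and $\Theta(\theta)=\int_0^\theta K$. The Bethe equations with label $\lambda$ are
\begin{equation}\label{bethe}
m\theta_l+\sum_{l'=1}^n\Theta(\theta_l-\theta_{l'})=2\pi\Big(\lambda_l+\frac{n+1}2-l\Big),\qquad 1\le l\le n.
\end{equation}
The Jacobian $M$ of the left side is $m$ times the identity plus a graph Laplacian with weights $K(\theta_l-\theta_{l'})>0$. So the left side is the gradient of a uniformly convex function, and there is a unique solution $\theta(\lambda)\in\mathbb R^n$ for every $\lambda\in\mathbb R^n$. The matrix $M^{-1}$ is symmetric, with non-negative entries and row sums $1/m$. Hence
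\begin{equation}\label{lip}
\sum_l|\theta_l(\lambda)-\theta_l(\lambda')|\le2\pi\|\lambda-\lambda'\|,\qquad\text{where }\ \|\lambda\|:=\frac1m\sum_l|\lambda_l| .
\end{equation}

Call $\lambda\in\Z^n$ \emph{admissible} if $\lambda_1\ge\dots\ge\lambda_n\ge\lambda_1-m$, and call $(\lambda_n+m,\lambda_1,\dots,\lambda_{n-1})$ its \emph{rotation}. For admissible $\lambda$ the function $z(\theta)=m\theta+\sum_l\Theta(\theta-\theta_l)$ is increasing and gains $2\pi(m+n)$ over a period, so $\theta_1>\dots>\theta_n>\theta_1-2\pi$. The $m+n$ points of the circle where $z\in2\pi(\Z+\frac{n-1}2)$ form the \emph{grid}. It consists of the $n$ roots $\theta_l$ and of $m$ \emph{holes}. Since $z'\asymp m$, consecutive grid points are at distance $\asymp1/m$. Also $z''=O(m)$.

The next result is essentially van Diejen's \cite{vD}. He factors out a different translation, so we include the argument. It holds for every $n\ge1$.

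\begin{Proposition}\label{spec}
The space $\mathcal H$ has an orthonormal basis $\psi_\lambda$, indexed by admissible $\lambda$ modulo rotation, such that $T(a)\psi_\lambda=\prod_l(1+ae^{\ii\theta_l(\lambda)})\,\psi_\lambda$ for all $a$. The vector $\psi=\psi_0$ can be chosen positive.
\end{Proposition}

\begin{proof}
Encode a row by $\beta_k=-j$ when $y_j<k\le y_{j+1}$. The map $y\mapsto(\beta_1,\dots,\beta_n)$ is a bijection onto admissible sequences, and turns $y\mapsto y+1$ into rotation. With $u_l=e^{\ii\theta_l(\lambda)}$, consider for $\beta\in\Z^n$ the Hall--Littlewood function
\[
\Psi_\beta=\sum_{w\in S_n}\prod_ku_{w(k)}^{\beta_k}\prod_{k<l}\frac{u_{w(k)}-qu_{w(l)}}{u_{w(k)}-u_{w(l)}}.
\]
We have $\Psi_0=(q;q)_n/(1-q)^n\neq0$ \cite[III.(1.4)]{Mac}. Pairing terms that differ by a transposition gives $\Psi_{\dots,k,k+1,\dots}=q\Psi_{\dots,k+1,k,\dots}$. Exponentiating \eqref{bethe} gives $u_l^m=\prod_{k\ne l}(u_k-qu_l)/(qu_k-u_l)$, which makes $\Psi$ invariant under rotation, term by term. So $\Psi$ defines a non-zero element of $\mathcal H$.

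Take a row with $y_0=0$, so that the blocks of equal entries of $\beta$ have the non-zero gaps as their sizes. Multiplying $\Psi_\beta$ by the $r$-th elementary symmetric polynomial in $u$ gives $\sum_{|S|=r}\Psi_{\beta+\mathbf 1_S}$. Reordering each block produces the $q$-binomial coefficients of $T_r$. Thus $\Psi$ is a joint eigenvector with the stated eigenvalues.

The set $\{u_l\}$ determines $\theta$ up to the moves $\theta\mapsto(\theta_n+2\pi,\theta_1,\dots,\theta_{n-1})$, which rotate $\lambda$. So we have found $\dim\mathcal H$ distinct joint eigenvalues. The $T_r$ therefore commute, and they are normal by \eqref{adj}.

Finally, $T_1$ is non-negative and irreducible. By the Perron--Frobenius theorem exactly one label maximizes $\sum_l\cos\theta_l(\lambda)$, and by continuity it does not depend on $q$. At $q=0$ the grid is equally spaced, and the maximum is attained by consecutive roots centered at the origin, that is by $\lambda=0$.
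\end{proof}

Write $\theta^0=\theta(0)$, $T(a)\psi=\Lambda(a)\psi$ and $H\psi=mw_m\psi$. The roots $\theta_l^0$ are symmetric about $0$, and they are all the grid points in $[-Q_m,Q_m]$, where $Q_m=\theta_1^0$. Counting roots and holes gives $c\le Q_m\le\pi-c$.

\subsection{The limit of long rows}
For $Q\in(0,\pi)$ and $f$ continuous on $[-Q,Q]$ define
\[
\cK f(\theta)=\frac1{2\pi}\int_{-Q}^QK(\theta-\theta')f(\theta')\,d\theta',\qquad f^\sharp=\sum_{k\ge0}\cK^kf,\qquad I[f]=\frac1{2\pi}\int_{-Q}^Qf^\sharp .
\]
The series converges because $K>0$ has mean one. Thus $f^\sharp$ solves $f^\sharp=f+\cK f^\sharp$, and it is defined wherever $f$ is. Since $K(\theta-\theta')\ge K(\theta+\theta')$ for $\theta,\theta'\in[0,\pi]$,
\begin{equation}\label{odd}
g\text{ odd and }g\ge0\text{ on }(0,\pi)\quad\Longrightarrow\quad g^\sharp\ge g\text{ on }(0,\pi).
\end{equation}

Let $K_\pm(\theta)=K(\theta\mp Q)/2\pi$ and $Z=1^\sharp(Q)$. Differentiating the integral equation for a smooth $f$ gives
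\begin{equation}\label{der}
\partial_Qf^\sharp=f^\sharp(Q)K_+^\sharp+f^\sharp(-Q)K_-^\sharp,\qquad
(f^\sharp)'=(f')^\sharp-f^\sharp(Q)K_+^\sharp+f^\sharp(-Q)K_-^\sharp .
\end{equation}
By the symmetry of $\cK$ we have $\int_{-Q}^QK_\pm^\sharp=Z-1$. Hence, for $f$ even and $g$ odd,
\begin{equation}\label{ids}
\partial_QI[f]=\frac Z\pi f^\sharp(Q),\qquad I[g']=\frac Z\pi g^\sharp(Q),\qquad \frac d{dQ}\frac{f^\sharp(Q)}Z=\frac{(f')^\sharp(Q)}Z .
\end{equation}
The first two identities follow by integrating \eqref{der}. The third follows from $\frac d{dQ}f^\sharp(Q)=(f')^\sharp(Q)+2K_-^\sharp(Q)f^\sharp(Q)$, applied to $f$ and to $1$.

\begin{Lemma}\label{limit}
There is a unique $Q=Q(\alpha)$ with $I[1]=\alpha$. As $m\to\infty$ we have $Q_m\to Q$ and $\frac1m\sum_lf(\theta_l^0)\to I[f]$, for every $f$ continuous on $(-\pi,\pi)$.
\end{Lemma}

\begin{proof}
Along a subsequence, $Q_m\to Q\in(0,\pi)$ and $z'/m\to\varrho$ uniformly. The roots being consecutive grid points, $\frac1m\sum_lf(\theta_l^0)\to\frac1{2\pi}\int_{-Q}^Qf\varrho$. Taking $f=K(\theta-\cdot)$ gives $\varrho=1^\sharp$, so the limit is $I[f]$. Taking $f=1$ gives $I[1]=\alpha$. This determines $Q$, because $\partial_QI[1]=Z^2/\pi>0$.
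\end{proof}

From now on $I$ is taken at $Q(\alpha)$. Define
\begin{equation}\label{wG}
w(\alpha)=(1-q)I[\cos],\qquad\Gamma(\alpha,\phi)=I\Big[\Re\frac{e^{\phi+\ii\theta}}{1+e^{\phi+\ii\theta}}\Big],\qquad g_\phi(\theta)=\frac{\sin\theta}{2(\cosh\phi+\cos\theta)} .
\end{equation}
By \eqref{odd} and \eqref{ids},
\begin{equation}\label{pos}
w=(1-q)\frac Z\pi\sin^\sharp(Q)>0,\qquad\partial_\phi\Gamma=I[g_\phi']=\frac Z\pi g_\phi^\sharp(Q)>0 .
\end{equation}
So $\Gamma(\alpha,\cdot)$ increases from $0$ to $\alpha$, and we may define a smooth function $v$ by
\begin{equation}\label{speed}
v(\alpha,\gamma)=\frac{w(\alpha)}a,\qquad\text{where } a=e^\phi\text{ and }\Gamma(\alpha,\phi)=\gamma .
\end{equation}
This fixes $a$ until Section \ref{sec.hess}. Note that $w_m\to w$, by Lemma \ref{limit}.

\subsection{The Gibbs measure on a cylinder}
Let $\mu=\Delta\psi^2$, a probability law on the gaps. The kernel
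\[
P(y',y)=\frac{T(a)^*(y',y)\,\psi(y)}{\Lambda(a)\,\psi(y')}
\]
is stochastic and preserves $\mu$. Let $\pi_m$ be the law of rows $y^m,y^{m-1},\dots,y^{-m}$, where $y^m$ has gaps distributed as $\mu$ and each further row is drawn from the one above with $P$. Local statistics of $\pi_m$ are translation invariant within the cylinder. By \eqref{adj}, the weight of a configuration is \eqref{weight} times $a^{\sum C_p}$ times factors that depend only on the two extreme rows. The sum $\sum C_p$ also depends only on these rows. So $\pi_m$ has the Gibbs property in any fixed finite set, once $m$ is large.

\section{The $q$-Whittaker dynamics}\label{sec.dyn}

\subsection{The infinite lattice}
The rates \eqref{rate}, with $0^0=1$, are at most $1/(1-q)$. Attach to each label an independent Poisson clock of rate $1/(1-q)$, whose rings carry independent uniform marks in $[0,1/(1-q)]$. A ring at $p=(i,j)$ is \emph{accepted} if its mark is less than the current value of $r_p$. In that case the heights in
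\[
V_p^+=\{(i',j):\ i'\ge i,\ y_{i',j}=y_p\}
\]
all increase by one. The configuration stays in $\Omega$, because $r_p=0$ when $B_p=0$.

Pushes have unbounded range, so this rule does not immediately define a process. As in \cite{Ton} we use a cut-off: $y^R(t)$ is the process that uses only the clocks in $\Box_R=[-R,R]^2$. Its restriction to $\Box_R$ depends only on these clocks and on the initial heights in $\Box_{R+1}$.

\subsection{The periodized dynamics}
On the cylinder, the bottom row evolves on its own with generator
\[
\cL=a^{-1}\psi^{-1}(H-mw_m)\psi .
\]
That is, it jumps from $y$ to $y+e_j$ at rate $a^{-1}(1-q^{\eta_j})\psi(y+e_j)/\psi(y)$, pushing the particles stacked above. All other rows follow the rule just described, with $m$-periodic clocks. The chain $\cL$ has constant total jump rate $mw_m/a$ and preserves $\mu$. Moreover $P\cL=\cL P$. On functions of the gaps this follows from Proposition \ref{spec}, and it extends to functions of rows because $T_r$ increases $y_0+\dots+y_{m-1}$ by exactly $r$.

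\begin{Lemma}\label{inter}
The law $\pi_m$ is stationary. In the stationary process, the pair $(y^i(0),y^i(t))$ has, for every row $i$, the same law as for the stationary chain $\cL$.
\end{Lemma}

\begin{proof}
Let $G_i$ be the generator of the rows up to $i$, which evolve autonomously. Let $\Pi_i$ be the conditional law of these rows given row $i$. It suffices to show that $\Pi_iG_i=\cL\Pi_i$, since then $\Pi_ie^{tG_i}=e^{t\cL}\Pi_i$. This is trivial for $i=-m$, and we argue by induction.

When row $i-1$ becomes $x$, row $i$ passes from $y'$ to the coordinatewise maximum $y'\vee x$. Row $i$ also has jumps of its own, with rates $r_j(x,y')$ given by \eqref{rate}; call their generator $G^x$. Using the induction hypothesis to sum over the rows below $i-1$, we are left to show that for $x\prec x'$
\begin{equation}\label{two}
\sum_yP(y',y)\cL(y,x)\mathbf 1_{x'=y'\vee x}+P(y',x)G^x(y',x')=\cL(y',x')P(x',x).
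\end{equation}
Both sides vanish unless $x'=y'$ or $x'=y'+e_j$. From \eqref{adj} one reads off, for $y\prec y'$,
\begin{align}
P(y',y)\,r_j(y,y')&=\cL(y',y'+e_j)\,P(y'+e_j,y),\label{own}\\
P(y',y)\,\cL(y,y+e_j)&=\cL(y',y'+e_j)\,P(y'+e_j,y+e_j)\qquad\text{if }y_j=y_j'.\label{push}
\end{align}
Indeed, in \eqref{own} the kernel \eqref{adj} changes by the factor $a\,r_j/(1-q^{\eta_j'})$, and in \eqref{push} by the factor $(1-q^{\eta_j})/(1-q^{\eta_j'})$.

Let $x'=y'+e_j$. Either $x\prec y'$ and \eqref{two} is \eqref{own}, or $x_j=x_j'$ and \eqref{two} is \eqref{push} with $y=x-e_j$. Now let $x'=y'$. By \eqref{own}, the left side of \eqref{two} is $(P\cL-\cL P)(y',x)+\cL(y',y')P(y',x)$, and the commutator vanishes.
\end{proof}

\section{Invariance of Gibbs measures and anisotropic KPZ behavior}\label{sec.main}

We can now state the result.

\begin{Theorem}\label{main}
For every $q\in[0,1)$ and $0<\gamma<\alpha<\infty$ there is a translation invariant Gibbs measure $\pi$ of slope $(\alpha,\gamma)$ with the following properties.
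\begin{enumerate}
\item[(a)] Let $y(0)$ have law $\pi$. Almost surely, for every $p$ and $t$, the trajectory $(y_p^R(s))_{s\le t}$ does not depend on $R$ once $R$ is large. The limit $y(t)$ is a Markov process that follows the rule of Section \ref{sec.dyn}, and $\pi$ is stationary for it.
\item[(b)] We have $\E[y_p(t)-y_p(0)]=v(\alpha,\gamma)\,t$, with $v$ given by \eqref{speed}, and $\det D^2v(\alpha,\gamma)<0$.
\item[(c)] For all large $t$ and $|p|$,
\[
\Var\big(y_0(t)-y_0(0)\big)\asymp\log t,\qquad\Var_\pi(y_p-y_0)\asymp\log|p| .
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
In \cite{CT} particles are unlabeled. To pass to that setting, multiply $\pi$ by the counting measure for $y_0$. The product is invariant under the dynamics, the translations of the lattice and the relabeling $j\mapsto j+1$. Its quotient by relabeling has mass $\E(A_p+1)=1+\alpha$. After normalization, it is a translation invariant and stationary law on occupation variables, with particle density $\rho_1=1/(1+\alpha)$.
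\end{Remark}

\begin{Remark}
For $q=0$ one has $1^\sharp=1+\alpha$ and $Q=\pi(1-\rho_1)$. With $\rho_2=\gamma\rho_1$ and $\rho_3=1-\rho_1-\rho_2$, formula \eqref{speed} gives the current $\rho_1v=\sin(\pi\rho_1)\sin(\pi\rho_3)/(\pi\sin(\pi\rho_2))$, in agreement with \cite{BF,CFT}.
\end{Remark}

The proof rests on two statements. The first concerns the stationary process on the cylinder and is proved in Section \ref{sec.fluct}.

\begin{Proposition}\label{est}
For the periodized dynamics started from $\pi_m$, the following hold.
\begin{enumerate}
\item[(i)] Uniformly in large $m$, $\PP(A_p\ge\ell)\lesssim e^{-c\ell}$ and $\E e^{y_p(t)-y_p(0)}\le e^{2t/a}$.
\item[(ii)] As $m\to\infty$, $\E A_p\to\alpha$, $\E C_p\to\gamma$ and $\E[y_p(t)-y_p(0)]\to vt$.
\item[(iii)] For large $t$ and $|p|$, the upper and lower limits as $m\to\infty$ of $\Var(y_0(t)-y_0(0))$ are $\asymp\log t$, and those of $\Var(y_p-y_0)$ are $\asymp\log|p|$.
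\end{enumerate}
\end{Proposition}

The second compares a process with its cut-off version. We say that $y(\cdot)$ \emph{obeys the clocks in $\Box_R$} if its coordinates are non-decreasing, every accepted ring in $\Box_R$ is executed, and every other jump of a particle $(i,j)\in\Box_R$ has size one and starts from the current height of $(-R-1,j)$. The periodized process has this property when $m>2R+3$.

Fix $p=(i_0,j_0)$ and $t$. Let $\mathcal G_R$ be the event that $A_{p'}(s)\le R^{1/4}$ for all $p'\in\Box_{R+1}$ and $s\le t$, and that $y_{-R-1,j_0}(t)\le y_p(0)-\gamma R/2$.

\begin{Lemma}\label{compare}
Suppose that $y(\cdot)$ obeys the clocks in $\Box_R$ and that $y^R(0)=y(0)$. If $R\ge R_0(p,t,q,\gamma)$, then
\[
\PP\big(\mathcal G_R\text{ holds and }y_p(s)\neq y_p^R(s)\text{ for some }s\le t\big)\le e^{-\sqrt R}.
\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{est}(i) the laws $\pi_m$ are tight. Let $\pi$ be a subsequential limit, and let $m\to\infty$ along that subsequence. The Gibbs property has finite range, so $\pi$ is a translation invariant Gibbs measure. Its slope is $(\alpha,\gamma)$, by (i) and (ii).

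Up to time $t$, a gap is at most its initial value plus the displacement of one particle. Thus (i), together with (ii), (iii) and Chebyshev's inequality, gives $\limsup_m\PP(\mathcal G_R^c)=O(R^{-2}\log R)$. By Lemma \ref{compare},
\begin{equation}\label{close}
\limsup_{m\to\infty}\PP\big(y_p\neq y_p^R\text{ somewhere on }[0,t]\big)\le\epsilon_R:=O(R^{-2}\log R),
\end{equation}
with constants depending also on $p$ and $t$.

Whether $y_p^R$ and $y_p^{R'}$ differ on $[0,t]$ depends on finitely many clocks and initial height differences. Under $\pi$, this event therefore has probability at most $\epsilon_R+\epsilon_{R'}$. Taking $R'=R+1$ and using the Borel--Cantelli lemma, we see that $y^R_p$ stabilizes. Letting $R'\to\infty$, we see that the limit $y_p$ differs from $y_p^R$ on $[0,t]$ with probability at most $\epsilon_R$.

Together with \eqref{close}, this shows that the finite-dimensional distributions of the periodized process converge to those of $y(\cdot)$. Stationarity follows from Lemma \ref{inter}. The exponential bounds (i) pass to the limit and give uniform integrability. So (ii) yields the speed and (iii) yields (c). The Hessian is treated in Section \ref{sec.hess}.

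It remains to check that the limit follows the rule and is Markov. It satisfies the same estimates as above, so $\PP(\mathcal G_R^c)=O(R^{-2}\log R)$. Almost surely, then, only finitely many particles below $p$ in its column reach the height $y_p(0)$ by time $t$. On these particles and their neighbors $y$ agrees with $y^R$ for large $R$. Hence the jumps of $p$ are exactly those prescribed by the accepted rings. In particular $y(s+\cdot)$ obeys the shifted clocks in every box. By Lemma \ref{compare} it is the limit of the cut-off processes started from $y(s)$, which gives the Markov property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{compare}]
We trace a disagreement backwards in time. Suppose that the two processes differ at $p'\in\Box_R$ at some time, and let $h$ be the larger of the two heights. Let $s$ be the time when the higher process jumped to $h$ at $p'$. At time $s$, the other process is at most $h-1$ at $p'$ and at all the labels below it in its column. There are three cases.
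\begin{itemize}
\item The jump is not caused by a ring in $\Box_R$. Then the higher process is $y$, and it had height $h-1$ in row $-R-1$ of this column. We stop.
\item The jump is caused by a ring at $p''\in\Box_R$, and the processes differ at $p''$ just before time $s$. We continue from there, with larger height $h-1$.
\item The jump is caused by a ring at $p''=(i,j)\in\Box_R$, and both processes have height $h-1$ there. Then only one of them accepted the ring. So they differ, just before time $s$, at one of $(i-1,j+1)$, $(i-1,j)$, $(i,j-1)$. On $\mathcal G_R$ the larger height at that label is at least $h-1-R^{1/4}$. We continue from there, or stop if the label is outside $\Box_R$.
\end{itemize}
Starting from $p$, we obtain a chain of $N$ rings in $\Box_R$. Their times decrease strictly, their rows do not increase, and consecutive columns differ by at most one. The procedure stops, because there are finitely many rings.

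If it stops in column $\pm(R+1)$, then $N\ge R-|j_0|$. Otherwise it stops in row $-R-1$, where $y^R$ never moves, in a column $j$ with $|j-j_0|\le N$. In this case $y_{-R-1,j}(t)\ge y_p(0)-N(1+R^{1/4})$, while on $\mathcal G_R$
\[
y_{-R-1,j}(t)\le y_p(0)-\gamma R/2+NR^{1/4}.
\]
In both cases $N\ge N_0:=\lceil R^{2/3}\rceil$ for large $R$. The expected number of chains of length $N_0$ starting in column $j_0$ is at most
\[
3^{N_0}\binom{2R+N_0}{N_0}\frac{(t/(1-q))^{N_0}}{N_0!}\le\Big(\frac{9e^2tR}{(1-q)N_0^2}\Big)^{N_0},
\]
which is less than $e^{-\sqrt R}$ for large $R$.
\end{proof}

\section{The low-lying spectrum}\label{sec.spec}

To each eigenvector $\psi_\lambda$ we associate
\[
\omega=mw_m-(1-q)\sum_le^{\ii\theta_l},\qquad E=\Re\omega\ge0,\qquad\tau=\frac{\prod_l(1+ae^{\ii\theta_l})}{\Lambda(a)},
\]
and the momentum $k\in(-\pi,\pi]\cap\frac{2\pi}m\Z$, defined by $T_n\psi_\lambda=e^{\ii k}\psi_\lambda$. Since $P$ is stochastic, $|\tau|\le1$.

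We would like to have $E\gtrsim|k|$. This is false in general: adding one to every $\lambda_l$ changes the momentum by $2\pi n/m$ but costs only $E=O(1/m)$. Such eigenvectors are detected by the imaginary part of $\omega$.

\begin{Proposition}\label{landau}
There is $\delta>0$ such that, for all large $m$, every eigenvector with $|\omega|\le\delta$ satisfies
\[
|k|+|\omega|+|1-\tau|\lesssim E\qquad\text{and}\qquad|\tau|\le e^{-cE}.
\]
\end{Proposition}

In this section $\cK$ and $\sharp$ are taken at $Q=Q_m$. Let $\zeta=\cos^\sharp(Q)/Z$ and $\varepsilon=(\cos-\zeta)^\sharp$, so that $\varepsilon(\pm Q)=0$. By \eqref{der} we have $\varepsilon'=-\sin^\sharp$. By \eqref{odd}, $\varepsilon$ is positive on $(-Q,Q)$ and negative on the rest of the circle, and
\begin{equation}\label{eps}
|\varepsilon(\theta)|\ge|\cos\theta-\cos Q|\gtrsim\big||\theta|-Q\big|,\qquad|\theta|\le\pi .
\end{equation}
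Let $\varepsilon_\pm$ be its positive and negative parts. Integrating $\cos-\zeta=\varepsilon-\cK\varepsilon$ over the circle gives $2\pi\zeta=\int\varepsilon_-\ge c$.

A \emph{defect} is a hole inside $(-Q,Q)$ or a root outside $[-Q,Q]$. Let $\mathcal D$ be the sum of $|\varepsilon|$ over all defects.

\begin{Lemma}\label{energy}
Keep $m$, $Q$ and $\varepsilon$ as above. For every $1\le n'\le n$ and every solution of the Bethe equations with $n'$ roots and admissible label,
\[
\sum_{l\le n}\cos\theta_l^0-\sum_{l\le n'}\cos\theta_l=\zeta(n-n')+\mathcal D+O(1/m).
\]
\end{Lemma}

\begin{proof}
By the definition of $z$ we have $\sum_l\cK\varepsilon(\theta_l)=\frac1{2\pi}\int\varepsilon_+(z'-m)$. The function $\varepsilon_+\circ z^{-1}$ is continuous, and its derivative has total variation $O(1/m)$ over a period. So the trapezoidal rule gives $\frac1{2\pi}\int\varepsilon_+z'=\sum_{\rm grid}\varepsilon_++O(1/m)$. Therefore
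\[
\sum_l(\cos\theta_l-\zeta)=\sum_{\rm roots}\varepsilon-\sum_{\rm grid}\varepsilon_++\frac m{2\pi}\int\varepsilon_++O(1/m)=\frac m{2\pi}\int\varepsilon_+-\mathcal D+O(1/m).
\]
Subtract this from the same identity for $\theta^0$, which has no defects.
\end{proof}

\begin{proof}[Proof of Proposition \ref{landau}]
Put $\delta'=\delta+1/m$, which we may take as small as we wish.

\smallskip\noindent\emph{Step 1: $\lambda$ is close to a constant.}
By Lemma \ref{energy} we have $\mathcal D\lesssim\delta'$, so by \eqref{eps} all defects are within $O(\delta')$ of $\pm Q$. Rotate $\lambda$ so that all roots lie in $(-\pi,\pi)$. Let $\theta_{l_0}$ be a root closest to $0$, and let $j=\lambda_{l_0}$. Then $|\lambda_l-j|$ is the number of holes between $\theta_{l_0}$ and $\theta_l$. In particular $\lambda_l=j$ if $|\theta_l|\le Q/2$, and otherwise $(\lambda_l-j)\theta_l\ge0$.

The sum $\sum_{l<l_0}(\lambda_l-j)$ counts the pairs formed by a hole in $(0,\pi)$ and a root to its right. In such a pair, a point that is farthest from $Q$ is a defect. A defect at distance $d$ from $Q$ plays this role in $O(md+1)$ pairs, and only $O(1)$ defects have $d<1/m$. By \eqref{eps} there are $O(m\mathcal D+1)$ pairs. The same holds for $l>l_0$. Hence $\|\lambda-j\|\lesssim\delta'$.

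\smallskip\noindent\emph{Step 2: the constant is zero.}
From \eqref{bethe} we have $\theta(\lambda)=\theta(\lambda-j)+2\pi j/m$, so by \eqref{lip}
\[
\sum_l|\theta_l-\theta_l^0-2\pi j/m|\lesssim\delta'.
\]
The term $l=l_0$ shows that $|j|<m/2$. Summing $e^{\ii\theta_l}$ gives
\[
\delta\ge|\omega|\ge mw_m|e^{2\pi\ii j/m}-1|-O(\delta')\ge4w_m|j|-O(\delta').
\]
Since $w_m\to w>0$, this forces $j=0$.

Put $d_l=\theta_l-\theta_l^0$, so that $\sum_l|d_l|\le2\pi\|\lambda\|\lesssim\delta'$. All roots stay a fixed distance from $\pi$, and therefore
\begin{equation}\label{up}
|k|+|\omega|+|1-\tau|\lesssim\|\lambda\| .
\end{equation}
By Step 1, $\lambda_l\ne0$ implies $|\theta_l^0|\ge Q/4$ and $\lambda_l\theta_l^0>0$. Thus $\lambda_l\sin\theta_l^0\gtrsim|\lambda_l|$ for all $l$.

\smallskip\noindent\emph{Step 3: linearization.}
Let $f(\theta)$ be either $\cos\theta$ or $\log|1+ae^{\ii\theta}|$. In both cases $g=-f'$ is odd and $g\gtrsim\sin$ on $(0,\pi)$. Let $M$ be the Jacobian at $\theta^0$. Taylor's formula in \eqref{bethe} shows that $2\pi\lambda-Md$ has $\ell^1$ norm $O(n\sum_ld_l^2)=O(m\|\lambda\|^2)$. The vector $\chi=M^{-1}(g(\theta_l^0))_l$ has entries $O(1/m)$, so
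\[
\sum_l\big(f(\theta_l^0)-f(\theta_l)\big)=\sum_lg(\theta_l^0)d_l+O(\|\lambda\|^2)=2\pi\sum_l\chi_l\lambda_l+O(\|\lambda\|^2).
\]
By symmetry $\chi_{n+1-l}=-\chi_l$. For $\theta_l^0>0$ the equation for $\chi$ then reads
\[
\Big(m+\sum_{l'}K(\theta_l^0-\theta_{l'}^0)\Big)\chi_l=g(\theta_l^0)+\sum_{l':\,\theta_{l'}^0>0}\big(K(\theta_l^0-\theta_{l'}^0)-K(\theta_l^0+\theta_{l'}^0)\big)\chi_{l'} .
\]
The coefficients on the right are non-negative, and their sum is smaller than the coefficient on the left. Iteration gives $\chi_l\gtrsim\sin\theta_l^0/m$. Hence $\sum_l\chi_l\lambda_l\gtrsim\|\lambda\|$, and this dominates the error when $\delta'$ is small.

The two choices of $f$ give $E\gtrsim\|\lambda\|$ and $-\log|\tau|\gtrsim\|\lambda\|$. With \eqref{up}, the proposition follows.
\end{proof}

\section{Fluctuations on the cylinder}\label{sec.fluct}

Here we prove Proposition \ref{est}. We write $\Re H=(H+H^*)/2$ and $\mathsf E=mw_m-\Re H$, so that $\mathsf E\psi_\lambda=E\psi_\lambda$.

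\begin{proof}[Proof of (i)]
By Lemma \ref{inter}, weighting each jump of one particle by $e$,
\[
\E e^{y_p(t)-y_p(0)}=\big(\psi,e^{t(H-mw_m+(e-1)h_0)/a}\psi\big)\le e^{(e-1)t/a}.
\]
The inequality holds because $\mathsf E\ge0$ and $\|h_0\|\le1$.

For the gaps we work in the orthonormal basis, where the matrix elements of $h_j$ do not involve $n$. By Lemma \ref{energy} and $\zeta\ge c$, there is a constant $\ell_0$ such that $mw_m-\Re H\ge6$ on configurations whose gaps sum to $n-\ell_0$. Let $\mathsf S$ lower $\eta_0$ by $\ell_0$. For $\ell\ge\ell_0$ put
\[
\varphi=\mathsf S\mathbf 1_{\eta_0\ge\ell}\psi,\qquad s_\ell=\mu(\eta_0\ge\ell)=\|\varphi\|^2 .
\]
All terms of $\Re H$ commute with $\mathsf S\mathbf 1_{\eta_0\ge\ell}$ except $H'=\Re(h_0+h_1)$. Hence
\[
(mw_m-\Re H)\varphi=\mathsf S\mathbf 1_{\eta_0\ge\ell}H'\psi-H'\varphi .
\]
The operator $H'$ has norm at most $2$ and changes $\eta_0$ by one. Taking the scalar product with $\varphi$ gives $6s_\ell\le2\sqrt{s_\ell s_{\ell-1}}+2s_\ell$, that is $s_\ell\le s_{\ell-1}/4$.
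\end{proof}

\begin{proof}[Proof of (ii)]
Clearly $\E A_p=n/m$. Let $\bar y=\frac1m\sum_{j=0}^{m-1}(y_j-jn/m)$.

Since $\psi$ is an eigenvector of every $T_r^*$, the increment $|\xi|=m(\bar y^i-\bar y^{i-1})$ has generating function $u\mapsto\Lambda(au)/\Lambda(a)$, whatever the row $y^i$. These increments are thus independent. Their variance is $(a\partial_a)^2\log\Lambda=O(m)$, and their mean is $\sum_lae^{\ii\theta_l^0}/(1+ae^{\ii\theta_l^0})$. By Lemma \ref{limit}, $\E C_p\to\Gamma(\alpha,\log a)=\gamma$.

For the chain $\cL$, the variable $m(\bar y(t)-\bar y(0))$ is Poisson with mean $tmw_m/a$. So $\E[y_p(t)-y_p(0)]=tw_m/a\to vt$.
\end{proof}

\begin{proof}[Proof of (iii)]
We have just seen that increments of $\bar y$ over a fixed time or a fixed number of rows have variance $O(1/m)$. We may therefore replace $y_0$ by $F=y_0-\bar y$, which is a function of the gaps with mean zero. Let $\nu$ be the measure that gives mass $|(\psi_\lambda,F\psi)|^2$ to the eigenvector $\psi_\lambda$, and let $\nu_k$ be its restriction to momentum $k$. By Lemma \ref{inter} and the definition of $\pi_m$, for $s\ge0$ and $r\in\Z$,
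\begin{align}
\E\big(F(y^0(t))-F(y^0(0))\big)^2&=2\int(1-\Re e^{-t\omega/a})\,d\nu,\label{vt}\\
\E\big(F(\sigma^ry^{-s})-F(y^0)\big)^2&=2\int\big(1-\Re(e^{\ii kr}\bar\tau^s)\big)\,d\nu .\label{vs}
\end{align}
By translation invariance it suffices to consider $p=(-s,r)$. We claim (see the proof below) that $\nu_0=0$ and that, for $k\neq0$,
\begin{equation}\label{sum}
\int E\,d\nu_k=\frac{w_m}{2m},\qquad\int|\omega|^2d\nu\le1,\qquad\int E|\omega|^2d\nu_k\lesssim\frac{k^2}m .
\end{equation}

\noindent\emph{Upper bounds.}
By the second sum rule, the set $\{|\omega|>\delta\}$ has mass at most $\delta^{-2}$. On its complement, Proposition \ref{landau} shows that the integrands in \eqref{vt} and \eqref{vs} are $O(\min(1,xE))$, with $x=t$ and $x=|p|$ respectively. There we also have $E\gtrsim|k|$, so that $\min(1,xE)\lesssim E\min(|k|^{-1},x)$. By the first sum rule, both integrals are
\[
\lesssim1+\frac1m\sum_{k\neq0}\min(|k|^{-1},x)\lesssim\log(2+x).
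\]

\noindent\emph{Lower bounds.}
Let $\mathcal S_k$ be the set of eigenvectors with momentum $k$ and $|\omega|\le b|k|$. By the third sum rule, if $b$ is a large constant then the complement of $\mathcal S_k$ carries at most half of $\int E\,d\nu_k$. Hence
\[
\nu(\mathcal S_k)\ge\frac{w_m}{4bm|k|}.
\]
For $|k|\le k_0:=\min(1,\delta/b)$, Proposition \ref{landau} gives $E\gtrsim|k|$ and $|\tau|\le e^{-c|k|}$ on $\mathcal S_k$. The integrands are non-negative, so we may restrict to these sets. As $m\to\infty$, the lower limit of \eqref{vt} is then
\[
\gtrsim\int_0^{k_0}(1-e^{-ctk})\frac{dk}k\gtrsim\log t .
\]
In the same way, the lower limit of \eqref{vs} is $\gtrsim\log s$ for large $s$, whatever $r$. For $s=0$ and large $|r|$ it is $\gtrsim\int_0^{k_0}(1-\cos kr)\,dk/k\gtrsim\log|r|$.

Fix a small $\epsilon>0$. If $s\ge|p|^\epsilon$, the first of these two bounds suffices. Otherwise $|r|\ge|p|/2$, and we use the triangle inequality in $L^2$ with the intermediate point $(0,r)$. The horizontal increment has variance $\gtrsim\log|p|$. The vertical one has variance $\lesssim\log(2+|p|^\epsilon)$, which is much smaller if $\epsilon$ is small.
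\end{proof}

\begin{proof}[Proof of \eqref{sum}]
The component of $F\psi$ with momentum $k$ is $F_k\psi$, where $F_k=\frac1m\sum_je^{-\ii kj}F\circ\sigma^j$. Since $F\circ\sigma^j=y_j-jn/m-\bar y$, we have $F_0=0$. For $k\ne0$,
\[
F_k(y+e_j)-F_k(y)=\frac{e^{-\ii kj}}m,\qquad\text{so that}\qquad[H,F_k]=J_k:=\frac1m\sum_je^{-\ii kj}h_j .
\]
The first sum rule is the formula for the Dirichlet form of $\cL$:
\[
(F_k\psi,\mathsf EF_k\psi)=\frac12\sum_{y,j}\Delta(y)\psi(y)(1-q^{\eta_j})\psi(y+e_j)\,|F_k(y+e_j)-F_k(y)|^2=\frac{(\psi,H\psi)}{2m^2}.
\]
Next, $J_k\psi=(H-mw_m)F_k\psi$ has spectral measure $|\omega|^2\nu_k$. The vectors $J_k\psi$ are orthogonal and their sum over all $k$ is $h_0\psi$. This gives the second sum rule.

For the third, consider
\[
\Phi(k)=m\big(\psi,[J_k^*,[\mathsf E,J_k]]\psi\big)=m(J_k\psi,\mathsf EJ_k\psi)+m(J_k^*\psi,\mathsf EJ_k^*\psi).
\]
Both terms on the right are non-negative, and the first is $m\int E|\omega|^2d\nu_k$. By locality and translation invariance,
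\[
\Phi(k)=\sum_{|j|\le2}e^{\ii kj}\big(\psi,[h_j^*,[\mathsf E,h_0]]\psi\big),
\]
a trigonometric polynomial with bounded coefficients. Moreover $\Phi(0)=0$, because $J_0=H/m$ commutes with $\mathsf E$. Hence $\Phi(k)\le\Phi(k)+\Phi(-k)-2\Phi(0)\lesssim k^2$.
\end{proof}

\section{The Hessian of the speed}\label{sec.hess}

We complete the proof of Theorem \ref{main} by showing that $\det D^2v<0$. Now $(\alpha,\phi)$ ranges over $(0,\infty)\times\mathbb R$, and subscripts $\alpha,\gamma,\phi$ denote derivatives, except in $g_\phi$.

Since $d\alpha/dQ=Z^2/\pi$, the identities \eqref{ids} give, for even $f$,
\begin{equation}\label{wave}
\partial_\alpha I[f]=\frac{f^\sharp(Q)}Z,\qquad\partial_\alpha^2I[f]=\frac\pi{Z^3}(f')^\sharp(Q)=\kappa^2I[f''],\qquad\kappa=\frac\pi{Z^2}.
\end{equation}
Both $\Gamma$ and $V=w(\alpha)e^{-\phi}=(1-q)I[e^{-\phi}\cos\theta]$ are obtained by applying $I$ to a harmonic function of $(\phi,\theta)$ that is even in $\theta$. So both are annihilated by $\partial_\alpha^2+\kappa^2\partial_\phi^2$. Applying this operator to $V=v(\alpha,\Gamma)$ gives
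\[
v_{\alpha\alpha}+2\Gamma_\alpha v_{\alpha\gamma}+(\Gamma_\alpha^2+\kappa^2\Gamma_\phi^2)\,v_{\gamma\gamma}=0 .
\]
The coefficients form a positive definite matrix. Hence $\det D^2v<0$ unless $D^2v=0$.

Put $U=\Gamma_\phi>0$. Then $v_\gamma(\alpha,\Gamma)=-e^{-\phi}w/U$, and differentiating in $\alpha$ gives
\[
v_{\alpha\gamma}+\Gamma_\alpha v_{\gamma\gamma}=e^{-\phi}\,\frac W{U^2},\qquad W:=wU_\alpha-w'U .
\]
It only remains to prove the following.

\begin{Lemma}
We have $W>0$ on $(0,\infty)\times\mathbb R$.
\end{Lemma}

\begin{proof}
From $w''=-\kappa^2w$ and $U_{\alpha\alpha}=-\kappa^2U_{\phi\phi}$ we get $W_\alpha=\kappa^2w(U-U_{\phi\phi})$. It follows that
\begin{equation}\label{ell}
w^2\,\partial_\alpha\Big(\frac{W_\alpha}{\kappa^2w^2}\Big)+W_{\phi\phi}-W=0 .
\end{equation}
We will apply the maximum principle, so we study $W$ near the boundary. Write $\{f,g\}=(fg'-f'g)(Q)$ and $S=\sin^\sharp$. By \eqref{pos}, \eqref{wave} and \eqref{der},
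\[
W=\frac{1-q}\pi\big(S(Q)(g_\phi')^\sharp(Q)-\cos^\sharp(Q)g_\phi^\sharp(Q)\big)=\frac{1-q}\pi\{S,g_\phi^\sharp\}.
\]
On $(0,\pi)$ we have $0\le g_\phi\le\frac12\tan(\theta/2)$, and $g_\phi'$ is bounded on compact subsets of $(-\pi,\pi)$, uniformly in $\phi$. So $W\to0$ as $\alpha\to0$, uniformly in $\phi$. As $|\phi|\to\infty$ both $g_\phi$ and $g_\phi'$ tend to $0$, so $W\to0$ locally uniformly in $\alpha$.

Now let $\alpha\to\infty$, so that $d=\pi-Q\to0$. Constants in the rest of the proof depend only on $q$. On odd functions $\cK$ has $L^1(-Q,Q)$ norm at most $1-\min K<1$. Therefore $S$ is odd and periodic, with derivatives of every order bounded uniformly in $Q$. Likewise $g_\phi^\sharp-g_\phi=\cK g_\phi^\sharp$ is odd and periodic, with $C^1$ norm $O(\log(1/d))$. Both functions vanish at $\pi$, so
\[
\{S,g_\phi^\sharp-g_\phi\}=O(d\log(1/d)).
\]
Write $S=\varsigma\sin$ and $g_\phi=G\sin$. By \eqref{odd}, $\varsigma\ge1$. The function $\varsigma$ is even about $\pi$ and has bounded second derivative, so $\varsigma'(Q)=O(d)$. Also $G'(Q)\ge0$ and $G(Q)=O(d^{-2})$. Hence
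\[
\{S,g_\phi\}=\sin^2Q\,(\varsigma G'-\varsigma'G)(Q)\ge-O(d).
\]
Thus $\liminf_{\alpha\to\infty}\inf_\phi W\ge0$.

If $W$ took a negative value, it would have a negative interior minimum, which \eqref{ell} forbids. So $W\ge0$, and by the strong maximum principle either $W>0$ everywhere or $W\equiv0$. In the second case $U_{\phi\phi}=U$. This is impossible, because for fixed $\alpha$ the function $U$ is positive and bounded on $\mathbb R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} A. Borodin, I. Corwin, \emph{Macdonald processes}, Probab. Theory Relat. Fields {\bf 158} (2014), 225--400.
\bibitem{BCF} A. Borodin, I. Corwin, P. L. Ferrari, \emph{Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes}, arXiv:1612.00321.
\bibitem{BCT} A. Borodin, I. Corwin, F. L. Toninelli, \emph{Stochastic heat equation limit of a $(2+1)$d growth model}, arXiv:1601.02767.
\bibitem{BF} A. Borodin, P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. {\bf 325} (2014), 603--684.
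\bibitem{BT} A. Borodin, F. L. Toninelli, \emph{Two-dimensional anisotropic KPZ growth and limit shapes}, arXiv:1806.10467.
\bibitem{CFT} S. Chhita, P. L. Ferrari, F. L. Toninelli, \emph{Speed and fluctuations for some driven dimer models}, Ann. Inst. Henri Poincar\'e D {\bf 6} (2019), 489--532.
\bibitem{CT} I. Corwin, F. L. Toninelli, \emph{Stationary measure of the driven two-dimensional $q$-Whittaker particle system on the torus}, arXiv:1509.01605.
\bibitem{DF} P. Diaconis, J. A. Fill, \emph{Strong stationary times via a new form of duality}, Ann. Probab. {\bf 18} (1990), 1483--1522.
\bibitem{vD} J. F. van Diejen, \emph{Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle}, arXiv:math-ph/0604029.
\bibitem{DKMO} H. Duminil-Copin, A. Karrila, I. Manolescu, M. Oulamara, \emph{Delocalization of the height function of the six-vertex model}, arXiv:2012.13750.
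\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.
\bibitem{Fey} R. P. Feynman, \emph{Atomic theory of the two-fluid model of liquid helium}, Phys. Rev. {\bf 94} (1954), 262--277.
\bibitem{Korff} C. Korff, \emph{Cylindric versions of specialised Macdonald functions and a deformed Verlinde algebra}, arXiv:1110.6356.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{RS} N. Reshetikhin, A. Sridhar, \emph{Integrability of limit shapes of the six vertex model}, arXiv:1510.01053.
\bibitem{Ton} F. L. Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, arXiv:1503.05339.
\bibitem{Wolf} D. E. Wolf, \emph{Kinetic roughening of vicinal surfaces}, Phys. Rev. Lett. {\bf 67} (1991), 1783--1786.
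\bibitem{YY} C. N. Yang, C. P. Yang, \emph{Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction}, J. Math. Phys. {\bf 10} (1969), 1115--1122.
\end{thebibliography}
\end{document}
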